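\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\db}{\overline\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Rigidity for real critical exponents]
{Rigidity of infinitely renormalizable unimodal maps with large real critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell\ge 30$ be any real number. We prove that two $C^2$ infinitely
renormalizable unimodal maps with critical exponent $\ell$ and the same
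bounded combinatorial type have exponentially converging renormalizations,
and that their Cantor attractors are $C^{1+\alpha}$ conjugate. Earlier
results required $\ell$ to be an even integer, or close to one by an amount
depending on the combinatorics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to the universality picture of Coullet--Tresser and Feigenbaum,
the fine geometry of the Cantor attractor of a unimodal map is determined by
its combinatorics and by the order of the critical point. This is observed
numerically for every real order $\ell>1$. The known proofs, however, extend
the map to a holomorphic branched covering, and this is possible only when
$\ell$ is an even integer. Here we prove universality and rigidity for a
whole half-line of real exponents.

A unimodal map $f$ is {\it $C^2$ with critical exponent $\ell$} if
$f=\phi\circ p\circ\xi$, where $p(x)=|x|^\ell$ and $\phi,\xi$ are $C^2$
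diffeomorphisms. Its critical point is denoted by $c_f$. An interval $J$
around $c_f$ is {\it periodic} of period $q\ge2$ if $f^q(J)\subset J$ and
$J,\dots,f^{q-1}(J)$ have disjoint interiors. The map is {\it infinitely
renormalizable} if infinitely many periods $q_1<q_2<\cdots$ occur. Its type
is {\it bounded by $N$} if $q_{n+1}/q_n\le N$ for all $n\ge0$, where $q_0=1$.
Two such maps have the {\it same combinatorial type} if
$f^i(c_f)\mapsto g^i(c_g)$ preserves order.

\begin{theorem}\label{main}
For every $N$ there is an open set $U_N\subset(1,\infty)$, containing the
half-line $[30,\infty)$ and all positive even integers, with the following
property. Let $f$ and $g$ be $C^2$ infinitely renormalizable unimodal maps
with the same critical exponent $\ell\in U_N$ and the same combinatorial
type, bounded by $N$. Then there is a $C^{1+\alpha}$ diffeomorphism $h$ of
$\R$ with $h(f^i(c_f))=g^i(c_g)$ for all $i\ge0$.
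\end{theorem}

The number $\alpha>0$ depends only on $\ell$ and $N$. Note that the
half-line does not depend on $N$. Theorem~\ref{main} comes from the following
statement about the renormalization operator $R$, which is defined in
Section~\ref{towers}.

\begin{theorem}\label{conv}
Let $\ell\in U_N$.
\begin{enumerate}
\item There is $\eta=\eta(\ell,N)<1$ such that
$\|R^nf-R^ng\|_{C^0}=O(\eta^n)$ for any normalized maps $f$ and $g$ as in
Theorem~\ref{main}.
\item Each periodic combinatorial type bounded by $N$ is the type of exactly
one $C^2$ periodic point of $R$ with exponent $\ell$. This point depends real
analytically on $\ell$.
\end{enumerate}
\end{theorem}

In particular, for every real $\ell\ge30$ the period doubling operator has a
unique fixed point, and it attracts all $C^2$ maps of its type.

The case $\ell=2$ of Theorem~\ref{main} is the theorem of de Melo and Pinto
\cite{MP}, which rests on the work of Sullivan \cite{Su}, McMullen \cite{Mc}
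and Lyubich \cite{Ly}. De Faria, de Melo and Pinto \cite{FMP} then proved the
hyperbolicity of $R$ for smooth maps. Avila and Lyubich \cite{AL} proved
exponential convergence for analytic maps of any even exponent and any
combinatorics. For arbitrary $\ell>1$, Martens \cite{Ma} showed that periodic
points of $R$ exist. Cruz and Smania \cite{CS} studied exponents near the
even integers. The closest result to ours is that of Gorbovickis and
Yampolsky \cite{GY}. They proved hyperbolicity and $C^{1+\alpha}$ rigidity
for analytic maps when $\ell$ lies in an unspecified neighborhood, depending
on $N$, of the even integers. For the related question of monotonicity in the
family $|x|^\ell+c$, see \cite{LSS} and the preprint \cite{BR}.

A tower is a bi-infinite orbit of $R$ that satisfies the real bounds. A
deformation of a tower is an orbit of the derivative of $R$ along it (see
Section~\ref{towers} for both definitions). Our main lemma is not
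perturbative.

\begin{lemma}\label{key}
If $\ell\ge30$, every bounded deformation of a tower of bounded type and
exponent $\ell$ is zero.
\end{lemma}

The theorems follow from Lemma~\ref{key} in three steps. First, periodic
points of $R$ cannot bifurcate as $\ell$ varies in $[30,\infty)$. So their
number can be computed at an even integer, where there is one of each type.
Second, the lemma lets us close up almost periodic orbits of $R$. If $R^nf$
and $R^ng$ did not approach each other, this would give two periodic points
of the same type. Third, the lemma shows that orbits which approach each
other do so exponentially fast.

We now describe the proof of Lemma~\ref{key}. A bounded deformation gives an
invariant Zygmund vector field on $\R$. For even $\ell$ one would extend it
to the upper half-plane and pull the extension back by $z^\ell$, which
preserves the size of its $\db$-derivative. For other $\ell$, the sectors of
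angle $\pi/\ell$ laid out from the two ends of the real axis do not fit
together, and a gap remains around the imaginary axis. We fill this gap by an
explicit formula (Lemma~\ref{gap}). The filling may increase the supremum of
the $\db$-derivative. It does not increase its quadratic means with respect
to weights whose logarithm is $4$-Lipschitz in the hyperbolic metric, and
this class of weights is invariant under all univalent maps
(Lemma~\ref{weights}). The preimages of the gap tile the half-plane, so
spreading the filling over them gives a new extension of the same vector
field (Lemma~\ref{spread}). Repeating the operation makes the quadratic means
tend to zero. Hence the vector field is affine.

Several ingredients are borrowed. The pull-back argument is Sullivan's
\cite{Su}, and an infinitesimal form of it appears in \cite{ALM}. Towers are
due to McMullen \cite{Mc}. Transfer operators on quadratic differentials are
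used in \cite{Ts,LSS}. Letting $R$ depend analytically on $\ell$ is the
method of \cite{GY}. The deduction of hyperbolic behavior from the absence of
bounded tangent orbits goes back to Ma\~n\'e and to Sacker and Sell, and was
applied to renormalization by Smania \cite{Sm}.

One expects Theorem~\ref{main} to hold for all $\ell>1$. We do not prove
this: exponents below $30$ that are not close to an even integer remain open.

\section{Deforming towers}\label{towers}

A map $f=\phi\circ p$ is {\it normalized} if it acts on $I=[-1,1]$ and
$f(\pm1)=-1$. We describe it by $\psi=\phi^{-1}$, so that $\psi\circ f=p$ and
$\psi(-1)=1$. Suppose that $f$ has a periodic interval. Take the least period
$q$ and the largest symmetric periodic interval of that period. One of its
endpoints, call it $-\lambda$, is fixed by $f^q$. The {\it renormalization}
$$
Rf(x)=f^q(\lambda x)/\lambda
$$
is again normalized. Its {\it type} is the order of the $q$ intervals on the
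line. The combinatorial type of an infinitely renormalizable map is the same
information as the sequence of types of its successive renormalizations.

Any map in Theorem~\ref{main} becomes normalized after conjugating by $\xi$
and passing to a rescaled return map. Its postcritical set is a finite union
of $C^2$ diffeomorphic copies of the postcritical set of the return map. So
we only consider normalized maps.

Fix $N$ and a compact interval $L\subset(1,\infty)$ of exponents. The letters
$C$ and $c$ denote large and small positive constants, which may change from
line to line.

\subsection{Real bounds}

Let $\Delta_{n,i}$, for $0\le i<q_n$, be the convex hull of
$\{f^{i+jq_n}(0):j\ge0\}$. These are the {\it intervals of generation $n$}.
Removing the intervals of generation $n+1$ from them leaves the {\it gaps of
generation $n+1$}. Write $\psi_n$ and $\lambda_n$ for the objects $\psi$ and
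$\lambda$ of $R^nf$. Put $\C_\delta=(\C\setminus\R)\cup(-1-3\delta,1+3\delta)$.

\begin{theorem}[Sullivan \cite{Su}; see {\cite[Chapter VI]{MS}}]\label{real}
There are $\delta>0$, $\gamma<1$ and a compact family $\cE$ of real univalent
maps $\psi:\C_\delta\to\C$ with $\psi(-1)=1$ such that the following holds.
Let $f$ be a $C^2$ infinitely renormalizable map with exponent in $L$ and
type bounded by $N$. Then there is $C$, depending on $f$ only through the
$C^2$ norms of $\phi^{\pm1}$, such that for $n\ge C$:
\begin{enumerate}
\item $\delta\le|\lambda_n|\le1-\delta$, and each interval or gap of
generation $n+1$ is at least $\delta$ times as long as the interval of
generation $n$ containing it;
\item for $0<i<q_n$, the function $\log|Df^{q_n-i}|$ has Lipschitz constant
at most $C/|\Delta_{n,i}|$ on $\Delta_{n,i}$;
\item $\psi_n$ is within $C\gamma^n$ of an element of $\cE$, in the $C^1$
norm on its domain.
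\end{enumerate}
\end{theorem}

These bounds are often written for $\ell=2$, but they are the part of the
theory that is valid for every real exponent (compare \cite{Ma,GY}). The
shortest interval argument and the Koebe principle give (i) and (ii). Then
the intervals of generation $n$ have exponentially small total length, and
(iii) follows on replacing each factor $\phi$ of $f^{q_n}$ by an affine map.
The map $p$ enters only through its negative Schwarzian derivative and the
identity $p''/p'=(\ell-1)/x$. So the constants are uniform for $\ell\in L$.

A {\it tower} is a sequence $(f_k)_{k\in\Z}$ with $f_{k+1}=Rf_k$, with
periods at most $N$, and with all $\psi_k\in\cE$. Let $\Lambda_\ell$ be the
set of maps that occur in towers of exponent $\ell$, and let
$\Lambda=\{(\ell,\psi):\ell\in L,\ \psi\in\Lambda_\ell\}$.

The maps of a tower have negative Schwarzian derivative, and each cycle of
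$f_k$ is part of an interior cycle of $f_{k-1}$. By Singer's theorem
\cite[Chapter II]{MS}, {\it all these cycles are repelling}. In particular an
increasing branch of an iterate has at most one fixed point. By
Theorem~\ref{real}(i), periodic intervals do not degenerate in limits, and
the limit intervals are maximal because their boundary cycles repel. Hence
$\Lambda$ is compact. By Theorem~\ref{real}(iii), it contains every
accumulation point of every sequence $R^nf$ as above. In particular it
contains the $C^2$ periodic points of $R$.

We use the following form of the known theory for even exponents. It is due
to Sullivan, McMullen and Lyubich \cite{Su,Mc,Ly}; see \cite{AL} for higher
degree, and \cite{FMP,GY} for this formulation.

\begin{theorem}\label{even}
Let $\ell$ be an even integer.
\begin{enumerate}
\item Every bi-infinite sequence of types with periods at most $N$ is
realized by exactly one tower.
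\item For arbitrarily small $r>0$, the set $\Lambda_\ell$ is uniformly
hyperbolic for an iterate of $R$ acting on the maps $\phi$ that are
holomorphic in the $r$-neighborhood of $[0,1]$.
\end{enumerate}
\end{theorem}

For $\ell\ge30$ we need only part (i), and only for periodic sequences.

\subsection{Renormalization as an analytic operator}

Let $\cB$ be the real Banach space of bounded holomorphic functions on
$\Omega=\{|z|<1+\delta\}$ that are real on $\Omega\cap\R$. Let $\cB_0$ and
$\cB_1$ be the subsets where the value at $-1$ is $0$ and $1$, respectively.

\begin{lemma}\label{operator}
Some iterate $\cR=R^{n_*}$ is a real analytic map from a neighborhood of
$\Lambda$ in $\R\times\cB_1$ to the bounded holomorphic functions on
$\{|z|<1+2\delta\}$. In particular its derivative $D\cR:\cB_0\to\cB_0$ with
respect to $\psi$ is compact.
\end{lemma}

\begin{proof}
Let $q$ and $\lambda$ be the period and the scaling factor of $R^{n_*}$. Then
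\begin{equation}\label{formula}
\cR\psi(z)=|\lambda|^{-\ell}\,\psi\circ g_1\circ\dots\circ g_{q-1}(\lambda z),
\qquad g_i=\pm\psi^{1/\ell},
\end{equation}
where the sign of $g_i$ is that of $f^i(0)$. Let $\psi\in\Lambda_\ell$. Since
$\cR\psi\in\cE$, no root in \eqref{formula} meets its singularity for
$z\in\C_\delta$. So the partial compositions
$g_i\circ\dots\circ g_{q-1}(\lambda z)$, $1\le i\le q$, are univalent there.
They map an interval of definite size onto the intervals of generation $n_*$.
The latter are uniformly short for large $n_*$, and they stay away from
$\pm1$. By the Koebe theorem we can fix $n_*$ so that
\begin{equation}\label{inside}
\text{all partial compositions map $\{|z|\le1+2\delta\}$ into the unit disk.}
\end{equation}
The arguments of the roots then stay in a compact subset of
$\C\setminus(-\infty,0]$. These conditions are open. The periodic intervals
persist under $C^1$ perturbations, because their boundary cycles repel and
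the critical orbit misses their boundaries. For the same reason $\lambda$ is
analytic in $(\ell,\psi)$. So \eqref{formula} holds and is analytic near
$\Lambda$.
\end{proof}

The proof also shows that the types of the first $n_*$ renormalizations are
locally constant near $\Lambda$.

From now on we keep only every $n_*$-th map of a tower, so that
$\psi_{k+1}=\cR\psi_k$, and $\lambda_k$ is the scaling factor of this step. A
{\it deformation} of the tower is a sequence $\dot\psi_k\in\cB_0$, $k\in\Z$,
with $\dot\psi_{k+1}=D\cR(\psi_k)\dot\psi_k$. It is {\it bounded} if
$\sup_k\|\dot\psi_k\|<\infty$.

\subsection{Invariant vector fields}\label{fields}

Fix a tower and a bounded deformation. A dot denotes the derivative in the
direction of the deformation. Define $s_0=1$ and $s_{k+1}=\lambda_ks_k$, and
put
$$
I_k=(-|s_k|,|s_k|),\qquad F_k(x)=s_kf_k(x/s_k),\qquad
\Psi_k(z)=|s_k|^\ell\psi_k(z/s_k).
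$$
Then $\Psi_k\circ F_k=p$. Near $\overline{I_{k+1}}$ the map $F_{k+1}$ is an
iterate of $F_k$. Both relations can be differentiated along the deformation.
The numbers $\tau_k=\dot s_k/s_k$ satisfy $\tau_0=0$ and
$|\tau_{k+1}-\tau_k|\le C$.

The {\it level} of $x\ne0$ is the integer $k(x)=k$ with
$x\in I_k\setminus I_{k+1}$. Let $F(x)=F_{k(x)}(x)$. The map $F$ does not
decrease levels, and $c\le|F'|\le C$.

\begin{lemma}\label{expand}
There is $n_0$ such that $|x|\,|DF^{n_0}(x)|\ge4|F^{n_0}(x)|$ wherever
$F^{n_0}$ is defined.
\end{lemma}

\begin{proof}
By Ma\~n\'e's theorem \cite[Chapter III]{MS} and the compactness of
$\Lambda$, the derivative along $n$ consecutive steps taken in one level is
at least $c(1+c)^n$.

Next we consider changes of level. Write $F_{j+1}=F_j^q$. By compactness
there is $\varepsilon>0$ such that $T_{j+1}=(1+\varepsilon)I_{j+1}$ lies in
$I_j$ and contains no point $F_j^a(0)$ with $0<a<q$. Suppose that $x\in I_j$
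first enters $I_{j+1}$ at time $n$. Consider the maximal monotone branch of
$F_j^n$ at $x$. An endpoint of its image either lies in $\partial I_j$ or has
the form $F_j^a(0)$. In the second case $F_j^a$ is monotone between $0$ and a
point $x'\notin I_{j+1}$ with $F_j^a(x')\in I_{j+1}$. We cannot have $a>q$,
since $F_{j+1}$ vanishes in each half of $I_{j+1}$. We cannot have $a=q$,
since $F_{j+1}$ maps $0$ into $I_{j+1}$ and $\partial I_{j+1}$ into itself.
So the inverse branch extends to a map $T_{j+1}\to I_j$.

This inverse branch has nonnegative Schwarzian derivative. As a map from
$T_{j+1}$ to $T_j$, it therefore contracts the Poincar\'e metrics by the
factor $(1+\varepsilon)^{-1}$. It follows that the first entry from $I_k$
into $I_j$ has derivative at least $c(1+\varepsilon)^{j-k}|s_j/s_k|$.

Thus, in the metric $|dx|/|x|$, every orbit segment has derivative at least
$c$. A long segment either crosses many levels or stays long in one level. In
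both cases its derivative is large.
\end{proof}

A continuous function $v:\R\to\R$ is {\it Zygmund} if
$|v(x+r)-2v(x)+v(x-r)|\le Cr$ for all $x$ and all $r>0$.

\begin{lemma}\label{zygmund}
There are Zygmund functions $v$ and $u$ on $\R$, vanishing at $0$, such that
\begin{equation}\label{equiv}
u\circ p=p'\,v,\qquad u\circ\Psi_k=\Psi_k'\,v+\dot\Psi_k\quad
\text{on }(1+\delta)I_k ,
\end{equation}
and $|v(x)-\tau_kx|\le C|s_k|$ on $I_{k-1}$, for every $k$.
\end{lemma}

\begin{proof}
We solve the linearized conjugacy equation for $F$ by a series, and then
estimate the variation of cross-ratios.

For $x$ of level $k$ put
$$
e(x)=s_k\dot f_k(x/s_k)+(\tau_k-\tau_{k(F(x))})F(x),
$$
omitting the last term if $F(x)=0$. Then $|e(x)|\le C|x|$. Define $v(0)=0$
and
$$
v(x)=\tau_{k(x)}x-\sum_{n\ge0}\frac{e(F^n(x))}{DF^{n+1}(x)},
$$
where the sum stops if the orbit reaches $0$. By Lemma~\ref{expand} the sum
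is $O(|x|)$. This gives the stated bound, and also
$v(x)=O(|x|\log|x|)$ at infinity.

Let $E_k=v\circ F_k-F_k'v-\dot F_k$. Since
$\dot F_k=\tau_k(F_k-xF_k')+s_k\dot f_k(x/s_k)$, the definition of $v$ gives
$E_k=0$ at points of level $k$. Let $x\in I_{k+1}\setminus\{0\}$ and write
$F_{k+1}=F_k^q$. The points $F_k^i(x)$, $0<i<q$, have level $k$. So the chain
rule gives $E_{k+1}(x)=DF_k^{q-1}(F_k(x))\,E_k(x)$. By induction on
$k(x)-k$,
\begin{equation}\label{cohom}
v\circ F_k=F_k'v+\dot F_k\quad\text{on }I_k\setminus\{0\}.
\end{equation}
Iterating the equation for $F_{k-1}$ shows that \eqref{cohom} also holds up
to distance $c|s_k|$ outside $I_k$.

For $X=(x_0,x_1,x_2,x_3)$, let $\chi(X)$ be the derivative of
$$
\log\frac{(x_1-x_0)(x_3-x_2)}{(x_2-x_0)(x_3-x_1)}
$$
when each $x_i$ moves with velocity $v(x_i)$. Let $X$ be equally spaced, with
step $r$. Then $2r\chi(X)$ is the third difference of $v$. We claim that
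$|\chi(X)|\le C$.

Choose $x\ne0$ in $X$, and apply to all of $X$ the maps $F_k$ that are used
along the $F$-orbit of $x$. Let $X_i$ be the successive images and
$\varepsilon_i=\operatorname{diam}X_i/|F^i(x)|$. Stop at the first $n$ for
which $\varepsilon_n$ exceeds a small fixed constant. Each earlier step has
distortion $1+O(\varepsilon_i)$. So $\varepsilon_{i+1}\ge c\varepsilon_i$,
and $\varepsilon_{i+n_0}\ge2\varepsilon_i$ for $i+n_0\le n$ by
Lemma~\ref{expand}. Hence $n$ is finite and $\sum_{i<n}\varepsilon_i\le C$.

The logarithm of the cross-ratio distortion of an analytic diffeomorphism is
analytic in the four points and in the map. It vanishes to second order when
the points coincide. In the moving coordinate $x/s_k$, the velocities
$(v(x)-\tau_kx)/s_k$ of the points and the velocity $\dot f_k$ of the map are
bounded. So \eqref{cohom} gives
$|\chi(X_{i+1})-\chi(X_i)|\le C\varepsilon_i$. Finally $X_n$ lies in some
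$I_k$ whose length is comparable to each of the three spacings of $X_n$.
Linear fields do not contribute to $\chi$, so $|\chi(X_n)|\le C$. This proves
the claim.

The centered second differences of $v$ therefore satisfy
$d_{2r}(x)=4d_r(x)+O(r)$. Hence $d_r(x)=4^{-j}d_{2^jr}(x)+O(r)$ uniformly in
$j$, and letting $j\to\infty$ gives $d_r(x)=O(r)$. A locally bounded function
with this property is continuous. So $v$ is Zygmund.

Define $u$ on $\Psi_k((1+\delta)I_k)$ by the second formula in \eqref{equiv}.
The map $\Psi_{k+1}$ is $\Psi_k$ composed with inverse branches of $F_k$. So
these definitions agree, by \eqref{inside} and \eqref{cohom}. The intervals
$\Psi_k(I_k)\supset(-c|s_k|^\ell,|s_k|^\ell)$ exhaust $\R$. After rescaling,
$u(w)-\ell\tau_kw$ is the image of the bounded Zygmund field $v-\tau_kx$
under $\psi_k$, plus the bounded analytic field
$\dot\psi_k\circ\psi_k^{-1}$. So $u$ is Zygmund on $\Psi_k(I_k)$, with a
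constant independent of $k$. Differentiating $\Psi_k\circ F_k=p$ and using
\eqref{cohom} gives $u\circ p=p'v$ away from $0$, and hence also at $0$.
\end{proof}

Note that $v$ is odd, by the first formula in \eqref{equiv}.

\section{Extending vector fields}

In this section $\ell\ge30$, and $u$ and $v$ are given by
Lemma~\ref{zygmund}. We first recall some classical facts about extensions of
vector fields to the upper half-plane $\HH$.

\subsection{Beltrami differentials}

We identify the lower half-plane with $\HH$ by complex conjugation, and all
objects are taken to be symmetric under it. In this way each $\Psi_k$ is a
univalent map of $\HH$ into itself. A univalent map $\Phi$ pulls back
Beltrami differentials, quadratic differentials and area densities by
$$
\Phi^*\mu=(\mu\circ\Phi)\,\overline{\Phi'}/\Phi',\qquad
\Phi^*Q=(Q\circ\Phi)(\Phi')^2,\qquad
\Phi^*\rho=(\rho\circ\Phi)|\Phi'|^2 .
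$$

We say that $\mu\in L^\infty(\HH)$ {\it represents} $u$ if $\mu=\db V$ in the
sense of distributions, where $V$ is continuous on $\overline\HH$, equals $u$
on $\R$, and is $o(|z|^2)$ at infinity. We use two standard facts (see
\cite{GL,GS}).

\begin{enumerate}
\item Every Zygmund function has a representative.
\item Suppose that $\mu$ represents $u$. Then $\mu'$ represents $u$ if and
only if $\int_\HH(\mu-\mu')Q=0$ for all integrable holomorphic $Q$. It
suffices to test the functions $Q(z)=(z-\overline{z_0})^{-4}$, $z_0\in\HH$.
\end{enumerate}

So $\langle Q,u\rangle=\Re\int_\HH Q\mu$ does not depend on the
representative, and $|\langle Q,u\rangle|\le C\int_\HH|Q|$. We call the
complex multiples of the functions $(z-\overline{z_0})^{-4}$ {\it test
differentials}.

\subsection{Weights}

A {\it weight} is a positive function $\rho$ on $\HH$ such that
$\log\big(\rho(z)(\Im z)^2\big)$ is $4$-Lipschitz in the metric $|dz|/\Im z$.
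For example, $|Q|$ is an integrable weight for every nonzero test
differential $Q$. A sum of weights is a weight, unless it is infinite
everywhere.

\begin{lemma}\label{weights}
If $\rho$ is a weight and $\Phi:\HH\to\HH$ is univalent, then $\Phi^*\rho$ is
a weight.
\end{lemma}

\begin{proof}
Pass to the unit disk, with the given point and its image at the origin, so
that $\Phi(z)=a_1z+a_2z^2+\cdots$. Pick's inequality for bounded univalent
functions says that $|a_2|\le2|a_1|(1-|a_1|)$. The logarithm of the
hyperbolic derivative of $\Phi$ has hyperbolic gradient of length $|a_2/a_1|$
at $0$. So the gradient to be estimated has length at most
$4|a_1|+2|a_2/a_1|\le4$.
\end{proof}

We use $z$ for the variable of $v$ and $w$ for the variable of $u$. The
coordinate $\zeta=t+iy=\pi^{-1}\log w$ identifies the upper half of the
$w$-plane with the strip $\Sigma=\{0<y<1\}$. Let $\cP$ be the set of
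probability densities $\omega$ on $\Sigma$ with $|\nabla\log\omega|\le1$.
Each $\omega\in\cP$ is a weight when written in the coordinate $w$. Indeed,
the hyperbolic gradient of $\log(\omega\sin^2\pi y)$ has length at most
$2+1/\pi$.

\subsection{Filling the gap}

Let $d=\lfloor\ell/2\rfloor-2$, so that $2\le\ell/2-d<3$. The {\it sectors}
are the sets
$$
j\pi/\ell<\arg z<(j+1)\pi/\ell,\qquad 0\le j\le d-2,
$$
and their mirror images in the imaginary axis. Continuing $p$ analytically
from the two half-axes gives a map $P$ that sends each sector univalently
onto $\HH$. The remaining open angle around the imaginary axis is the {\it
gap} $G$. Its half-opening is less than $4\pi/\ell$. Put
$G_0=\{|\arg z-\pi/2|<\pi/\ell\}\subset G$.

\begin{lemma}\label{gap}
Let $\mu$ represent $u$. Then there is $\nu$ representing $v$ with the
following properties:
\begin{enumerate}
\item $\nu=P^*\mu$ on every sector;
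\item in the coordinate $\log z$, the differential $\nu$ is real on $G_0$;
\item for every weight $\rho$ with $\int_G\rho=1$ there is $\omega\in\cP$
with $|\nabla\log\omega|\le3/5$ such that, writing $\mu$ in the coordinate
$\zeta$,
$$
\int_G|\nu|^2\rho\le\int_\Sigma\big(|\mu|^2-10^{-3}(\Im\mu)^2\big)\,\omega .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Near the imaginary axis we replace the vector field by its angular mean. This
saves the angular variance of $\mu$, but creates a jump. We remove the jump
by a field whose $\db$-derivative is purely imaginary, so that it does not
interact with the mean of $\mu$, which is real. We then check that the cost
is less than the saving.

\smallskip
{\it Construction.} On the first quadrant use the coordinate
$\zeta=t+iy=(\ell/\pi)\log z$. The quadrant becomes $0<y<\ell/2$, and its
intersection with $G$ becomes $y>d-1$. The map $P$ folds the quadrant onto
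$\Sigma$ along the lines $y\in\Z$.

Let $V$ be the extension of $u$ with $\db V=\mu$, written as a vector field
on $\Sigma$. It is real on $\partial\Sigma$. Extend $V$ and $\mu$ to $\C$ by
reflections. Put
$$
M(t)=\int_0^1\Re V\,dy,\qquad m(t)=\tfrac12M'(t)=\int_0^1\Re\mu\,dy,\qquad
V-M=A+iB .
$$
Since $u(0)=0$, we have $V=o(e^{\pi|t|})$ at both ends of the cylinder
$\C/2i\Z$. So $V-M$ is the convolution of $\mu-m$ with the integrable kernel
$\frac12(\coth(\pi\zeta/2)-\operatorname{sign}t)$. Thus $V-M$ is bounded, and
its gradient is uniformly locally square integrable. The function $B$
vanishes on the lines $y\in\Z$, and $A$ has mean zero on each vertical
segment between two of them. Let $a(t)=A(t,d)$.

The field $W_0$ equal to $V$ for $y<d$ and to $M$ for $y>d$ satisfies
$$
\db W_0=\mu\,1_{y<d}+m\,1_{y>d}-\tfrac i2\,a\,\delta_{y=d}.
$$
For $0<h<1$, let $U_h$ be the bounded harmonic function on $|y|<h$ with
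boundary values $a$ on both sides, and let $a_h=U_h(\cdot,0)$. Let $\Gamma_h$
be the bounded solution of $\Delta\Gamma_h=a\,\delta_{y=d}$ in $|y-d|<h$ with
zero boundary values, extended by zero. Then, on $\C$,
$$
\Delta\Gamma_h=a\,\delta_{y=d}-\tfrac12a_h(\delta_{y=d-h}+\delta_{y=d+h}).
$$
Put $\Gamma=\int_0^1\Gamma_h\,dh$ and $W=W_0+\Gamma_y+i\Gamma_t$. Since
$\db(\Gamma_y+i\Gamma_t)=\frac i2\Delta\Gamma$, we get
\begin{equation}\label{nu}
\nu:=\db W=\mu\,1_{y<d}+m\,1_{y>d}-i\kappa,\qquad
\kappa(t,y)=\tfrac14\,a_{|y-d|}(t)\,1_{|y-d|<1}.
\end{equation}
As $\nu$ and $\Gamma$ are bounded, $W$ is continuous and $W-M$ is bounded.
The field $W$ equals $V$ for $y\le d-1$, and it equals the real field $M$ for
$y\ge d+1$. So it extends by reflection to the second quadrant. In the
coordinate $z$ it is $O(|z|(1+|\log|z||))$, and by \eqref{equiv} it equals
$v$ on $\R$. Hence $\nu$ represents $v$, and (i) and (ii) hold.

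\smallskip
{\it The weight.} We prove (iii) for the half of $G$ in the first quadrant.
The other half is symmetric, and the two estimates are added. Let $\sigma$ be
the density $\rho$ in the coordinate $\zeta$, and let
$\vartheta=\pi/2-\arg z$. The function $\log(\sigma\cos^2\vartheta)$ is
$4$-Lipschitz in the metric $\pi|d\zeta|/(\ell\cos\vartheta)$. On $G$ we have
$\vartheta<4\pi/30$, and so
\begin{equation}\label{thirty}
|\nabla\log\sigma|\le\frac\pi\ell\cdot\frac{4+2\sin\vartheta}{\cos\vartheta}
<0.56<\beta:=\frac35 .
\end{equation}
Let $\sigma_0(t)=\sigma(t,d)$. Write $\|\cdot\|$ for the $L^2$ norm with
density $\sigma_0(t)$, either on a horizontal line or on the strip $d-1<y<d$.
Put $E=\|\mu-m\|^2$.

\smallskip
{\it The size of $\kappa$.} Integrating by parts and using
$\|B\|\le\|B_y\|/\pi$, we get
\begin{align*}
4E&=\|A_t-B_y\|^2+\|A_y+B_t\|^2
=\|\nabla A\|^2+\|\nabla B\|^2-2\iint\sigma_0'A_yB\\
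&\ge\|A_y\|^2+\|B_y\|^2-\frac{2\beta}\pi\|A_y\|\,\|B_y\|
\ge\Big(1-\frac{\beta^2}{\pi^2}\Big)\|A_y\|^2 .
\end{align*}
Since $a=\int_{d-1}^d(y-d+1)A_y\,dy$, we have $\|a\|^2\le\|A_y\|^2/3$.

Next let $U=U_h$ and $J(y)=\|U(\cdot,y)\|$. Then
$$
JJ''+(J')^2=\int\big(\sigma_0U_y^2+\sigma_0U_t^2+\sigma_0'UU_t\big)\,dt
\ge(J')^2-\frac{\beta^2}4J^2 .
$$
As $J$ is even, it follows that $J(y)/\cos(\beta y/2)$ is nondecreasing on
$[0,h]$. So $\|a_h\|\le\|a\|/\cos(\beta/2)$. Altogether, for every $y$,
\begin{equation}\label{kappa}
\|\kappa(\cdot,y)\|\le
\frac{\sqrt E}{2\sqrt3\,\cos(\beta/2)\sqrt{1-\beta^2/\pi^2}}\le0.31\sqrt E .
\end{equation}

\smallskip
{\it The balance.} Let $g(t)=\int_d^{\ell/2}\sigma(t,y)\,dy$. Define
$\omega=\sigma+g$ on the strip $d-1<y<d$, which $P$ identifies with $\Sigma$.
Its mass is that of $\sigma$ on the half-gap. By \eqref{thirty},
$|\nabla\log\omega|\le\beta$ and $\omega\le20\sigma_0$. By \eqref{nu} and the
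definition of $m$,
$$
\iint_{y>d-1}\sigma|\nu|^2-\iint\omega|\mu|^2
=-2\iint_{d-1<y<d}\sigma\kappa\Im\mu+\iint\sigma\kappa^2
-\iint_{d-1<y<d}g\,|\mu-m|^2 .
$$
We have $e^{-\beta|y-d|}\le\sigma/\sigma_0\le e^{\beta|y-d|}$ and
$\ell/2-d\ge2$. Moreover
$$
\Big(\int_0^1e^{2\beta s}ds\Big)^{1/2}<1.4,\qquad
\int_0^1e^{\beta s}ds<1.4,\qquad \int_0^2e^{-\beta s}ds>1.16 .
$$
By \eqref{kappa} and $\|\Im\mu\|^2\le E$, the right side is therefore at most
$$
\big(2\cdot1.4\cdot0.31+2\cdot1.4\cdot0.31^2-1.16\big)E\le-0.02E
\le-10^{-3}\iint\omega(\Im\mu)^2 .
$$
This proves (iii).
\end{proof}

\subsection{Spreading the gap by the dynamics}

Let $\cA_k$ be the family of univalent maps of $\HH$ of the form
$$
\Phi=\Psi_k\circ r_1\circ\Psi_k\circ\dots\circ r_n\circ\Psi_k,\qquad n\ge0,
$$
where each $r_i$ is the inverse of $P$ on some sector. Since $G$ and the
sectors are pairwise disjoint, different words give disjoint sets $\Phi(G)$.
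By \eqref{formula}, $\cA_{k+1}\subset\cA_k$. So the sets $\Phi(G)$ with
$\Phi\in\cA=\bigcup_k\cA_k$ are pairwise disjoint.

The {\it $k$-orbit} of $w\in\HH$ is given by
$$
w_0=w,\qquad z_i=\Psi_k^{-1}(w_i),\qquad w_{i+1}=P(z_i).
$$
It stops when $w_i\notin\Psi_k(\HH)$, or when $z_i$ lies in no sector. Put
$$
D_k=\{z\in\HH:|z|<(1+\delta/2)|s_k|\},\qquad
\cC_\theta=\{z:\Im z>\theta|z|\}.
$$
Call the time $i$ {\it bad} if $w_i\notin\Psi_k(D_k)$, and let $b_k(w)$ be
the number of bad times. At bad times the relation \eqref{equiv} cannot be
used, so we have to show that they are rare.

\begin{lemma}\label{bad}
There are positive constants $\theta$, $c$ and $C$, independent of $k$, such
that
$$
b_k(w)\le C\big(n_k(w)+1_{|w|>c|s_k|^\ell}\big),
$$
where $n_k(w)$ is the number of times $i$ with
$z_i\in Y_k:=\cC_\theta\cap\{|z|>c|s_k|\}$.
\end{lemma}

\begin{proof}
We first show the following for small $\theta$ and $c$:
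\begin{equation}\label{escape}
z\notin\cC_\theta\cup D_k,\quad P(z)=\Psi_k(z')
\quad\Longrightarrow\quad \Re z\in I_{k-1},\quad|z'|\ge|z|+c|s_k| .
\end{equation}
Suppose that this fails along a sequence with $\theta,c\to0$. Let $j\le k-1$
be the level of $\Re z$. If $j\le k-2$, replace $k$ by $j+2$. This is allowed
because $\Psi_k(\HH)\subset\Psi_{j+2}(\HH)$. Rescale by $s_j$ and pass to a
limit of the towers and of the points. Then $z$ tends to a real point
$x\in\overline{I_j}\setminus I_{j+1}$ with $|x|>|s_k|$.

Write $F_k=F_j^q$. By \eqref{formula}, the first $q-1$ iterates of $z$ under
$\Psi_j^{-1}\circ P$ lie in the two sectors adjacent to $\R$, on the same
sides as the points $F_j^i(0)$. By induction on $i$, these iterates converge
to $F_j^i(x)$. Hence $F_j^i(x)F_j^i(0)\ge0$ for $0<i<q$, and so $F_j^q$ is
monotone between $0$ and $x$. If $k=j+2$ this is impossible, because
$F_{j+1}$ vanishes in each half of $I_{j+1}$. If $k=j+1$, then
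$z'\to F_j^q(x)$. The repelling point $-s_k$ is the only fixed point of the
increasing branch of $F_j^q$ through it. So $|F_j^q(x)|>|x|$. This
contradiction proves \eqref{escape}.

By \eqref{escape}, within a bounded number of steps after any bad time, the
orbit stops or visits $Y_k$. So $b_k\le C(n_k+1)$.

It remains to show that $b_k(w)=0$ if $n_k(w)=0$ and $|w|\le c|s_k|^\ell$.
Choose $r<1$ with $f(0)<r$ for all maps $f$ in $\Lambda$. These maps satisfy
$f(x)>-|x|$ for $|x|<1$, so they send $[-r,r]$ into its interior. Let
$|z|\le r|s_k|$ and $z\notin Y_k$. For small $\theta$ and $c$, the point
$P(z)$ is close to $p(rI_k)$ on the scale $|s_k|^\ell$. By compactness,
$P(z)=\Psi_k(z')$ with $|z'|\le r|s_k|$. Likewise $w=\Psi_k(z_0)$ with
$|z_0|\le r|s_k|$. By induction no time is bad.
\end{proof}

\begin{lemma}\label{tile}
For every integrable weight $\rho$ we have $\int_\HH b_k\rho\to0$ as
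$k\to-\infty$. For each $k$, almost every $k$-orbit is finite. The sets
$\Phi(G)$, $\Phi\in\cA$, cover $\HH$ up to measure zero.
\end{lemma}

\begin{proof}
Let $\hat\rho=\sum_{\Phi\in\cA}\Phi^*\rho$. By disjointness,
$\int_G\hat\rho\le\int_\HH\rho$. So $\hat\rho$ is a weight, by
Lemma~\ref{weights}. The values of a weight on an arc
$\cC_\theta\cap\{|z|=r\}$ are comparable, with a constant depending only on
$\theta$. Hence $\int_{\cC_\theta}\hat\rho<\infty$ for every $\theta>0$.

For any set $Y$, the number of times $i$ with $z_i\in Y$ has $\rho$-integral
at most $\int_Y\hat\rho$. So $\int n_k\rho\le\int_{Y_k}\hat\rho\to0$, and the
first assertion follows from Lemma~\ref{bad}.

It also follows that, for almost every $w$ and all $k$, the $k$-orbit visits
each cone $\cC_\theta$ finitely often. Suppose that such a $k$-orbit is
infinite. By Lemma~\ref{bad} it eventually stays in $D_k$. By \eqref{inside},
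the $(k-1)$-orbit, which is also infinite, eventually stays in
$|z|<|s_{k-1}|$. Along it the ratio $\Im z/|z|$ tends to $0$. Choose a late
point $z$ of this orbit at which the ratio is at least as large as at all
later points.

Let $x=\Re z$ and $x_j=F^j(x)$. Put $z^{(0)}=z$ and
$z^{(j+1)}=\Psi_{k(x_j)}^{-1}(P(z^{(j)}))$. These points belong to the same
$(k-1)$-orbit, because $\Psi_{k(x_j)}\in\cA_{k-1}$. For $j\le n_0$ we have
$$
z^{(j)}=x_j+i\,|DF^j(x)|\,(\Im z)(1+o(1)).
$$
Indeed, this formula and $\Im z^{(j)}=o(|z^{(j)}|)$ imply
$|z^{(j)}-x_j|=o(|x_j|)$, and Taylor's formula then gives the next step. By
Lemma~\ref{expand}, the ratio at $z^{(n_0)}$ is at least twice the ratio at
$z$. This contradiction proves the second assertion.

A finite orbit without bad times ends in $G$ or on the boundary of a sector.
So the third assertion follows from the first two.
\end{proof}

Let $\mu$ represent $u$, and let $\nu$ be given by Lemma~\ref{gap}. Define
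$\Theta\mu\in L^\infty(\HH)$ by
$$
\Phi^*(\Theta\mu)=\nu\ \text{ on }G,\qquad\text{for every }\Phi\in\cA .
$$

\begin{lemma}\label{spread}
The differential $\Theta\mu$ represents $u$.
\end{lemma}

\begin{proof}
We pull back a quadratic differential along the $k$-orbits. Errors occur only
at bad times.

For every integrable holomorphic $Q$ we claim that
\begin{equation}\label{step1}
|\langle Q,u\rangle-\langle\Psi_k^*Q,v\rangle|
\le C\int_{\HH\setminus\Psi_k(D_k)}|Q| ,
\end{equation}
with $C$ independent of $k$. Rescale so that $s_k=1$, and subtract the linear
fields $\tau_kz$ and $\ell\tau_kw$. The extensions $W$ of $v$ and $V$ of $u$
are then bounded on bounded sets, uniformly in $k$. By \eqref{equiv}, the
field $(\psi_k'W+\dot\psi_k)\circ\psi_k^{-1}$ is a second extension of $u$ on
$\psi_k(\Omega)$. Glue it to $V$ with a smooth cutoff that equals $1$ on
$\psi_k(D_k)$ and has compact support in $\psi_k(\Omega)$. We obtain a
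uniformly bounded representative of $u$ whose pull-back by $\psi_k$ equals
$\db W$ on $D_k$. This proves \eqref{step1}.

By Lemma~\ref{gap}(i), we also have the exact identity
\begin{equation}\label{step2}
\langle Q,v\rangle=\Re\int_GQ\nu+\sum_r\langle r^*Q,u\rangle ,
\end{equation}
where $r$ runs over the inverses of $P$ on the sectors.

Now let $Q$ be a test differential. Apply \eqref{step1} and \eqref{step2}
alternately, $n$ times each. The terms not yet expanded are bounded by $C$
times the integral of $|Q|$ over the set where $w_n$ is defined. By
Lemma~\ref{tile} this tends to $0$ as $n\to\infty$. Adding up the errors
gives
$$
\Big|\langle Q,u\rangle-\sum_{\Phi\in\cA_k}\Re\int_G(\Phi^*Q)\,\nu\Big|
\le C\int_\HH b_k|Q| .
$$
Let $k\to-\infty$. By Lemma~\ref{tile},
$\langle Q,u\rangle=\Re\int_\HH Q\,\Theta\mu$. This holds for both $Q$ and
$iQ$, so $\Theta\mu$ represents $u$.
\end{proof}

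\section{Proofs of the main results}

\subsection{Proof of Lemma \ref{key}}

Let $u$ and $v$ be given by Lemma~\ref{zygmund}. Choose a representative
$\mu_0$ of $u$ and put $\mu_{j+1}=\Theta\mu_j$. By Lemma~\ref{spread}, every
$\mu_j$ represents $u$. We write these differentials on $\Sigma$ and define
$$
\|\mu\|_*^2=\sup_{\omega\in\cP}\int_\Sigma|\mu|^2\omega .
$$

For $j\ge1$, Lemma~\ref{gap}(ii) determines the argument of $\mu_j$ on
$\Psi_k(G_0)$. At the point $\Psi_k(z)$ it equals
$\pm2\arg(z\Psi_k'(z)/\Psi_k(z))$ modulo $\pi$. Take
$\arg z=\pi/2+\pi/(2\ell)$ and $|z|=\varepsilon|s_k|$, with $\varepsilon$
small and fixed. Since $\psi_k(0)\ge c$, this argument is
$\pm\pi/\ell+O(\varepsilon)$. So for each $k$ there is a disk in $\Sigma$, of
fixed radius and located at $t=(\ell/\pi)\log|s_k|+O(1)$, on which
$|\Im\mu_j|\ge c|\mu_j|$ for all $j\ge1$.

Place a fixed small bump function on each of these disks, and let $\varphi$
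be their sum. We may assume that $0\le\varphi\le1/2$, that
$|\nabla\varphi|\le1/5$, and that
$$
10^{-3}(\Im\mu_j)^2\ge\varphi\,|\mu_j|^2\qquad(j\ge1).
$$
Consecutive disks are a bounded distance apart. So there is $c_0>0$ with
$\int\varphi\,\omega\ge c_0$ for all $\omega\in\cP$.

Take any element of $\cP$, write it as a weight $\rho$ in the coordinate $w$,
and put $\hat\rho=\sum_{\Phi\in\cA}\Phi^*\rho$. By Lemmas~\ref{weights} and
\ref{tile}, $\hat\rho$ is a weight and $\int_G\hat\rho=1$. Let $\nu_j$ and
$\omega$ be given by Lemma~\ref{gap} for $\mu_j$ and $\hat\rho$. Since
$|\nabla\log\omega|\le3/5$, the density $(1-\varphi)\omega$ is a multiple of
an element of $\cP$. Therefore, for $j\ge1$,
$$
\int_\HH|\mu_{j+1}|^2\rho=\int_G|\nu_j|^2\hat\rho
\le\int_\Sigma|\mu_j|^2(1-\varphi)\,\omega\le(1-c_0)\|\mu_j\|_*^2 .
$$
It follows that $\|\mu_j\|_*\to0$.

On $\Sigma$, a test differential $Q$ is $O(e^{-2\pi|t|})$. So
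$|\langle Q,u\rangle|\le C_Q\|\mu_j\|_*$ for all $j$, and thus
$\langle Q,u\rangle=0$. Hence $0$ represents $u$. By reflection and
Liouville's theorem, $u(w)=bw$ for some $b\in\R$. Now \eqref{equiv} gives
$v(x)=bx/\ell$ and
$$
\dot\psi_0(x)=b\,\big(\psi_0(x)-x\psi_0'(x)/\ell\big).
$$
At $x=-1$ this reads $0=b\,(1-1/f_0'(-1))$. The fixed point $-1$ is
repelling, so $b=0$ and $\dot\psi_0=0$. Shifting the index gives
$\dot\psi_k=0$ for every $k$. \qed

\subsection{Proof of Theorem \ref{conv}}

Call a compact interval $L$ of exponents {\it good} if it contains an even
integer and no tower with exponent in $L$ has a nonzero bounded deformation.
By Lemma~\ref{key}, every interval $[30,\ell_1]$ is good.

A small interval around any even integer $\ell_0$ is also good. Otherwise
there are towers with exponents tending to $\ell_0$ that have deformations
with $\sup_k\|\dot\psi_k\|=1$ and $\|\dot\psi_0\|\ge1/2$. By
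Lemma~\ref{operator} and Montel's theorem, a subsequence converges to a
nonzero bounded deformation with exponent $\ell_0$. The corresponding
variations $\dot\phi_k=-\phi_k'\cdot\dot\psi_k\circ\phi_k$ are bounded on a
fixed complex neighborhood of $[0,1]$. This contradicts
Theorem~\ref{even}(ii).

Let $U_N$ be the union of the interiors of these good intervals. Fix one of
them, $L$, and let $\ell\in L$.

\smallskip
{\it Periodic points.} Fix a periodic combinatorial type, and an integer
$n\ge1$ such that its period divides $nn_*$. Let $X\subset\Lambda$ be the
compact set of pairs $(\ell',\psi)$ of this type with $\cR^n\psi=\psi$. At a
point of $X$, a fixed vector of $D\cR^n$ generates a bounded deformation, so
it is zero. As $D\cR^n$ is compact, $\mathrm{id}-D\cR^n$ is invertible.

By the implicit function theorem, the nearby solutions of $\cR^n\psi=\psi$
form an analytic graph over the exponent. They are periodic points of $R$ of
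the same type, so those with exponent in $L$ belong to $X$. Thus $X\to L$ is
a finite covering. By Theorem~\ref{even}(i), the fiber over an even integer
is a single point. So every fiber is a single point. Since $n$ may be
replaced by any multiple, this proves (ii).

\smallskip
{\it A uniform estimate.} An {\it $\varepsilon$-chain} is a sequence
$\psi_j\in\cB_1$ within $\varepsilon$ of $\Lambda_\ell$ such that
$\|\cR\psi_j-\psi_{j+1}\|\le\varepsilon$. We claim that there are $K$ and
$\varepsilon$ such that
\begin{equation}\label{uniform}
\|e_0\|\le\frac14\max_{|j|\le K}\|e_j\|
+K\max_{-K\le j<K}\|e_{j+1}-D\cR(\psi_j)e_j\|
\end{equation}
for all $\varepsilon$-chains and all vectors $e_j\in\cB_0$.

Suppose that this fails for every $K$ with $\varepsilon=1/K$, and normalize
$\max\|e_j\|=1$. Then $\|e_0\|>1/4$, and the last maximum is at most $1/K$.
Along a subsequence the chains converge to a tower. By Lemma~\ref{operator}
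the vectors $e_j$ converge too, along a further subsequence. Their limit is a
nonzero bounded deformation, which is impossible.

\smallskip
{\it Closing.} Consider a periodic $\varepsilon'$-chain of any period $n$,
with $\varepsilon'\le\varepsilon$. The operator
$(e_j)\mapsto(e_{j+1}-D\cR(\psi_j)e_j)$ on $n$-periodic sequences is an
isomorphism plus a compact operator. By \eqref{uniform} it is invertible, and
its inverse has norm at most $2K$ for the maximum norm. The second derivative
of $\cR$ is bounded near $\Lambda$. So for small $\varepsilon'$, the
contraction principle gives a periodic orbit of $\cR$ within $4K\varepsilon'$
of the chain. The required smallness does not depend on $n$.

\smallskip
{\it Convergence.} Let $\psi_j,\psi_j'\in\cE$ be the approximations to
$\cR^jf$ and $\cR^jg$ given by Theorem~\ref{real}(iii). They approach
$\Lambda_\ell$. For large $j$, formula \eqref{formula} applies on the real
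interval $[-1,0]$ both to $\cR^jf$ and to its approximation, and it is
Lipschitz in the map. So $\cR\psi_j-\psi_{j+1}$ is exponentially small on
$[-1,0]$. It is also bounded on $|z|<1+2\delta$. By the two-constants
theorem,
$$
\|\cR\psi_j-\psi_{j+1}\|\le C\gamma_1^j
$$
in $\cB$, where $\gamma_1=\gamma_1(N,L)<1$. The same holds for $\psi_j'$.

Let $d_j=\|\psi_j-\psi_j'\|$, and suppose that $d_j\ge c$ for infinitely many
$j$. As $\cE$ is compact, among these indices there are arbitrarily large
$i<j$ with $(\psi_i,\psi_i')$ arbitrarily close to $(\psi_j,\psi_j')$. Close
up both segments between $i$ and $j$. The types are locally constant near
$\Lambda$, so we get two distinct periodic points of the same type. This
contradicts (ii). Hence $d_j\to0$.

Finally apply \eqref{uniform} to $e_j=\psi_j'-\psi_j$, for which
$\|e_{j+1}-D\cR(\psi_j)e_j\|\le Cd_j^2+C\gamma_1^j$. For large $j$ we get
$$
\sup_{i\ge j}d_i\le\frac12\sup_{i\ge j-K}d_i+C\gamma_1^j .
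$$
So $d_j$ decays exponentially, at a rate depending only on $N$ and $L$. The
same then holds for $\|\cR^jf-\cR^jg\|_{C^0}$. Applying this to $R^if$ and
$R^ig$ for $0\le i<n_*$ proves (i). \qed

\subsection{Proof of Theorem \ref{main}}

The passage from exponential convergence to smoothness is
\cite[Theorem VI.9.4]{MS}. We recall the argument, since it has to be used
for an arbitrary exponent. Here indices refer again to $R$, not to $\cR$.

Let $h$ be the order preserving conjugacy between the postcritical sets. For
an interval or gap $\Delta$ of $f$, write $h\Delta$ for the corresponding one
of $g$. By Theorem~\ref{conv}, the scaling factors $\lambda_j$ of $f$ and $g$
are exponentially close, because $\lambda_j$ is a bounded iterate of $0$
under $R^jf$ divided by $R^{j+1}f(0)$.

Let $\Delta$ be an interval of generation $n$, and let $\Delta'\subset\Delta$
be an interval or gap of generation $n+1$. Put
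$m=n-\lfloor\varepsilon n\rfloor$. An iterate of $f$ carries the interval of
generation $m$ containing $\Delta$ diffeomorphically onto $\Delta_{m,0}$. By
Theorem~\ref{real}, it changes $|\Delta'|/|\Delta|$ by a factor
$1+O((1-\delta)^{n-m})$. The same holds for $g$.

In the coordinate of $R^mf$, the images of $\Delta$ and $\Delta'$ have length
at least $c\delta^{n-m}$. Their endpoints are obtained from $0$ by composing
$O(n-m+1)$ of the maps $R^jf$ and $x\mapsto\lambda_jx$, with $m\le j\le n+1$.
These maps are uniformly Lipschitz. So the endpoints for $f$ and for $g$
differ by $O(C^{n-m}\eta^m)$, where $C$ depends only on $\ell$ and $N$.
Choosing $\varepsilon$ small, we obtain $\eta_1=\eta_1(\ell,N)<1$ such that
$$
\frac{|h\Delta'|}{|\Delta'|}=\frac{|h\Delta|}{|\Delta|}\big(1+O(\eta_1^n)\big).
$$

Hence $|h\Delta|/|\Delta|$ converges to a positive limit $H(x)$ as $\Delta$
shrinks to a point $x$. By Theorem~\ref{real}(i), the function $H$ is
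$\alpha$-H\"older for some $\alpha=\alpha(\ell,N)>0$, and both postcritical
sets have measure zero. Summing over the gaps between two postcritical points
$x$ and $y$ gives
$$
h(y)-h(x)=H(x)(y-x)+O(|y-x|^{1+\alpha}).
$$
Extend $H$ to each gap $(x,y)$ by linear interpolation, and add a tent
function of height $O(|y-x|^\alpha)$ so that the integral over the gap is
$h(y)-h(x)$. The result is positive on all but finitely many gaps. On those,
use any positive smooth interpolation with the right integral. Extend $H$ by
constants outside the convex hull. A primitive of $H$ is the required
$C^{1+\alpha}$ diffeomorphism. \qed

\bigskip

Apart from leaving room for the sectors, the hypothesis $\ell\ge30$ was used
only in \eqref{thirty}, and the number $30$ is not optimal. For fixed $N$,
the proofs of Theorems~\ref{main} and \ref{conv} apply to any compact
interval of exponents that contains an even integer and on which the
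conclusion of Lemma~\ref{key} holds. We do not know whether that conclusion
holds for every $\ell>1$.

\end{document}
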